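\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\mod}[1]{\ ({\rm mod}\ #1)}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{Kloosterman sums over primes without exceptional characters}
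\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show unconditionally that $\sum_{p\le x}\Kl(h^2,p)=o(\pi(x))$ for almost all $h\le x^{1/15}$. We also show that this sum is at most $\frac3{10}\pi(x)$ in absolute value for all $h$ up to a small power of $x$, with only $(\log x)^{O(1)}$ exceptions. The main ingredient is an estimate for Kloosterman sums whose modulus is a product of three variables carrying arbitrary coefficients. It comes from the action of $\SL_2(\Z)$ on a signed graph of Farey fractions.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Kloosterman sums}

With $\e(z)=\e^{2\pi iz}$, let
\[
\Kl(a,n)=\frac1{\sqrt n}\ssum{\nu\mod n\\(\nu,n)=1}\e\Big(\frac{\nu+a\bar\nu}n\Big).
\]
Weil's bound $|\Kl(a,n)|\le\tau(n)$ gives
\begin{equation}\label{eq:weil}
\Big|\sum_{p\le x}\Kl(a,p)\Big|\le2\pi(x).
\end{equation}
Katz~\cite{Katz} proved that the numbers $\Kl(a,p)$ follow the Sato--Tate law when $a$ varies and $p$ is large. He conjectured the same law when $a\ne0$ is fixed and $p$ varies, which would make the left-hand side of \eqref{eq:weil} equal to $o(\pi(x))$. To our knowledge the constant $2$ has not been lowered for any fixed $a\neq0$. More is known for almost prime moduli. Fouvry and Michel~\cite{FM07} found sign changes of $\Kl(1,n)$ among the integers with at most $23$ prime factors. After a series of improvements, this number has been reduced to $3$, see Matom\"aki--Xi~\cite{MX} and Hu--Liu--Zhang~\cite{HLZ}.

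\subsubsection*{Removing the exceptional character}

For prime moduli, Drappeau and Maynard~\cite{DM} proved that
\[
\Big|\sum_{p<x}\Kl(1,p)\Big|\le\pi(x)\big(\epsilon+O_\epsilon(L(1,\chi)\log x)\big)
\]
whenever $\chi$ is a primitive real character whose conductor $D$ is at most a small power of $x$. This gives cancellation if there are Landau--Siegel zeros. Those zeros have now been excluded~\cite{OpenAI,Banks,Kerr}. Hence $L(1,\chi)\log D\gg1$, and the second term cannot be made small.

We replace the exceptional character by a very short average over the additive character defining the Kloosterman sum. If $p\nmid h$, changing $\e(\cdot/p)$ into $\e(h\,\cdot/p)$ turns $\Kl(a,p)$ into $\Kl(ah^2,p)$. We therefore fix an integer $a\ne0$ and study
\[
S(h)=\sum_{p\le x}\Kl(ah^2,p).
\]
The averaged results that we know of, such as those following from Michel~\cite{Michel} or Shparlinski~\cite{Shp}, rest on equidistribution modulo individual primes and need more than $x^{1/2}$ values of the parameter.

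\begin{theorem}\label{thm:main}
Let $\epsilon>0$, let $x$ be large in terms of $a$ and $\epsilon$, and let $H=x^\lambda$ with $\epsilon\le\lambda\le1/2$. Then
\[
\frac1H\sum_{h\le H}\Big|\sum_{p\le x}\Kl(ah^2,p)\Big|\le\pi(x)\Big(\epsilon+\frac3{10}\max(0,1-15\lambda)^2\Big).
\]
\end{theorem}

The second term vanishes for $\lambda\ge1/15$. If one only wants to improve on \eqref{eq:weil}, a power of $\log x$ values of $h$ is enough, and they may be chosen arbitrarily below a small power of $x$.

\begin{theorem}\label{thm:few}
There are absolute constants $A,c>0$ such that, for $x$ large in terms of $a$, the bound
\[
\Big|\sum_{p\le x}\Kl(ah^2,p)\Big|\le\frac3{10}\pi(x)
\]
holds for all positive integers $h\le x^c$ with at most $(\log x)^A$ exceptions.
\end{theorem}

\begin{corollary}
As $x\to\infty$, all but $o(H)$ integers $h\le H$ satisfy $|S(h)|\le\frac3{10}\pi(x)$ if $H=(\log x)^{A+1}$, and $S(h)=o(\pi(x))$ if $x^{1/15}\le H\le x^{1/2}$.
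\end{corollary}

\begin{proof}
The first claim is contained in Theorem~\ref{thm:few}. The second follows from Theorem~\ref{thm:main} and Markov's inequality.
\end{proof}

These results are unconditional, but they fall short of the conjecture in two ways. We cannot show that a prescribed value such as $h=1$ is not an exception. Also, for $\lambda<1/15$ we do not reach $o(\pi(x))$. The loss comes from an explicit family of products of three primes, described in the next section.

\subsection*{Notations}

We write $n\sim N$ for $N<n\le2N$, and $P^-(n)$ for the least prime factor of $n$, with $P^-(1)=\infty$. We put $K_n(y)=\Kl(ay^2,n)$ if $(y,n)=1$, and $K_n(y)=0$ otherwise. The symbol $K_n(y/y')$ means $K_n(y\overline{y'})$, and is $0$ if $(y',n)>1$. The function $K_n$ is real and even, and
\begin{equation}\label{eq:twist}
K_{mn}(y)=K_m(y/n)K_n(y/m)\qquad\text{for }(m,n)=1.
\end{equation}
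Throughout, $x$ is large in terms of $a$ and of all fixed parameters. The letter $\varpi$ denotes a positive number depending only on the parameter $\eta$ introduced below, not necessarily the same at each occurrence.

\section{Outline}

The Kuznetsov formula shows that the sequence $K_n(h)$ has level of distribution $1/2$. The sum $\sum_{d\mid n,\,d<\sqrt n}\mu(d)$ equals $1$ on primes, and it vanishes on composite numbers with a prime factor above $\sqrt n$. So it is enough to find cancellation over the $n\le x$ with no such factor. These can be written $n=pbc$, with $p$ prime and $b<c<\sqrt x$. The level $1/2$ is not quite attained, and we deal with the resulting boundary terms as in~\cite{DM}, using that the mean of $|K_p|$ is $8/3\pi<1$.

Let $P,B,C$ be the sizes of $p,b,c$. As in \cite[Proposition~7.2]{FM07}, we remove the factor $K_c$ by Cauchy's inequality and switch to the complementary divisor $m=(pb-p'b')/c$. This leads to
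\[
K_{pp'bb'}(hm)=K_q(hm/bb')\,K_b(hm/qb')\,K_{b'}(hm/qb),\qquad q=pp'.
\]
We regard the last two factors as arbitrary functions of two Farey fractions with denominators $b$ and $b'$. For fixed $q$ the sum is then a bilinear form on a graph of Farey fractions, whose edges carry the signs $K_q(hm/bb')$. The mean degree of this graph is about the number of values of $h$. This is why $h$ has to vary.

The graph is invariant under $\SL_2(\Z)$, so it is covered by copies of a single finite graph. The copies are indexed by vectors $v\in\Z^2$ of size $V\approx\sqrt x/P$. The signs are not invariant: they are algebraic functions of $v$, and their product along a cycle cancels when $v$ varies, provided that $V^2>q$. A general lemma turns any power saving for cycles into a saving for the bilinear form. This treats $P<x^{1/4}$, even for very sparse sets of $h$.

When $h$ runs up to $H=x^\lambda$, a small factor of $h$ is enough to provide the degree. The cofactor can be added to the variables $v$, and this extends the range to $P<(xH)^{1/4}$. If two of the three variables are within a factor $H$ of each other, we need no Cauchy inequality and use the third variable as $q$. What remains are the products of three primes $x^{u_1},x^{u_2},x^{u_3}$ with $(u_1,u_2,u_3)$ in
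\begin{equation}\label{eq:U}
\cU(\lambda)=\{u_1+u_2+u_3=1,\ \min(4u_1-1,\ u_2-u_1,\ u_3-u_2)>\lambda\}.
\end{equation}
We bound their contribution in absolute value. The set $\cU(\lambda)$ is empty for $\lambda\ge1/15$.

\section{Preparatory Lemmas}

\subsection{Level of distribution for Kloosterman sums}

We need a version of \cite[Proposition~2.1]{FM07} and \cite[Proposition~3.1]{DM} that is uniform in $h$.

\begin{proposition}\label{prop:level}
Let $\sigma>0$, and let $\phi$ be smooth with compact support in $(0,\infty)$. For $1\le h\le x^{1/2}$,
\[
\sum_{d\le x^{1/2-\sigma}}\Big|\sum_{n\equiv0\mod d}\phi\Big(\frac nx\Big)\Kl(ah^2,n)\Big|\ll_{a,\sigma,\phi}x^{1-\sigma/20}.
\]
\end{proposition}

\begin{proof}
Put $b=|a|h^2$ and $Y=4\pi\sqrt b/x$. Apply the Kuznetsov formula for $\Gamma_0(d)$ at the cusp $\infty$, with frequencies $1$ and $ah^2$ and test function $y\mapsto(Y/y)^{1/2}\phi(Y/y)$. The inner sum becomes $\sqrt x$ times a sum over the spectrum. We use the following facts from \cite[\S2]{Top}, which hold for either sign of $a$.

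The Bessel transforms are $\ll(1+|t_f|)^{-5/2}\log x$ on the holomorphic, Eisenstein and tempered Maass spectrum, where $t_f$ is the weight or the spectral parameter. They are $\ll Y^{-2|t_f|}\log x$ on the exceptional spectrum. Let $m\in\{1,b\}$ and $Z_m=(d,m)^{1/2}m^{1/2}/d$. The normalized Fourier coefficients satisfy
\[
\sum_{|t_f|\le T}|\rho_f(m)|^2\ll(xT)^{o(1)}(T^2+Z_m)\qquad(T\ge1)
\]
in each of the three parts of the spectrum. For $\max(1,1/Z_m)\le X\le x$ they also satisfy
\[
\sum_{f\text{ exceptional}}X^{4|t_f|}|\rho_f(m)|^2\ll x^{o(1)}(XZ_m)^{7/16}(1+Z_m),
\]
where the exponent comes from the Kim--Sarnak bound $|t_f|\le7/64$~\cite{Kim}.

Take $X_m=(|a|x/m)^{1/2}$, so that $1/Y\ll X_1X_b$. By Cauchy's inequality the inner sum is
\[
\ll x^{1/2+o(1)}(d,b)\Big(\frac{\sqrt x}d\Big)^{7/16}\Big(1+\frac{\sqrt b}d\Big)^{1/2}\ll x^{1/2+o(1)}(d,b)\Big(\frac{\sqrt x}d\Big)^{15/16}.
\]
Summing over $d$ gives $x^{1-\sigma/16+o(1)}$.
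\end{proof}

\subsection{Sieve weights}\label{sec:sieve}

Let $\delta$ be the reciprocal of a large integer, and put
\[
\kappa=\delta^{40},\qquad\sigma=4\delta^{39},\qquad z=x^\kappa.
\]
We call $n$ \emph{rough} if $P^-(n)>z$. In this subsection the implied constants are absolute. We use Shiu's bound~\cite{Shiu}: for multiplicative $f$ with $0\le f\le\tau^4$,
\begin{equation}\label{eq:shiu}
\sum_{n\le x}f(n)\ll\frac x{\log x}\exp\Big(\sum_{p\le x}\frac{f(p)}p\Big).
\end{equation}

\begin{lemma}\label{lem:sieve}
There are coefficients $|\theta_d|\le1$, supported on integers $d\le x^\sigma$ with no prime factor above $z$, such that $\theta(n)=\sum_{d\mid n}\theta_d$ satisfies
\[
\sum_{n\le x}\big|\theta(n)-\1_{n\text{ rough}}\big|\,\tau(n)^2\ll\delta\pi(x).
\]
\end{lemma}

\begin{proof}
We use the Brun--Hooley sieve~\cite{FH}. For $j\ge1$ let $n_j$ be the product of the primes dividing $n$ that lie in $(z^{2^{-j}},z^{2^{1-j}}]$, and put
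\[
\theta(n)=\prod_{j\ge1}\ \sum_{d\mid n_j,\ \omega(d)<j/\delta}\mu(d).
\]
The level is at most $z^{4/\delta}=x^\sigma$. The $j$-th factor differs from $\1_{n_j=1}$ by at most $\binom{\omega(n_j)}{j/\delta}\le2^{-j/\delta}3^{\omega(n_j)}$. Hence
\[
\big|\theta(n)-\1_{n\text{ rough}}\big|\le\sum_{J\ne\emptyset}\ \prod_{j\in J}2^{-j/\delta}3^{\omega(n_j)}\prod_{j\notin J}\1_{n_j=1}.
\]
The sum of $1/p$ over each of our intervals is $O(1)$. By \eqref{eq:shiu}, the sum in the lemma is therefore
\[
\ll\pi(x)\kappa^{-4}\sum_{J\neq\emptyset}\prod_{j\in J}O(2^{-j/\delta})\ll\pi(x)\kappa^{-4}2^{-1/\delta}\ll\delta\pi(x).\qedhere
\]
\end{proof}

The next lemma follows the treatment of the central sum in~\cite{DM}, which goes back to Hooley~\cite{Hooley} and Fouvry--Michel~\cite{FM03}. Let $\tau^*(n)$ count the divisors of $n$ with no prime factor above $x^{2\sigma}$.

\begin{lemma}\label{lem:hooley}
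Let $\alpha\in\{1/4,1/2\}$. Uniformly in $h$, the sum of $\tau^*(n)|K_n(h)|$ over the squarefree rough $n\in[\delta x,x]$ with a prime factor in $[x^\alpha,x^{\alpha+2\sigma}]$ is $\ll\delta\pi(x)$.
\end{lemma}

\begin{proof}
Write $n=pm$, where $p$ is the given prime, and $m=m_1m_2$, where $m_1$ collects the primes up to $x^\delta$. If $m_1>x^{1/8}$ then $\tau(n)^2\le2^{-1/(8\delta)}\tau(n)^3$. By \eqref{eq:shiu} these $n$ contribute $\ll2^{-1/(8\delta)}\kappa^{-8}\pi(x)\ll\delta\pi(x)$.

Now let $m_1\le x^{1/8}$. We have $|K_n(h)|\le2\tau(m_2)|K_{m_1}(h/m_2p)|$ and $x/m\ge x^{1/4}\ge m_1^2$. The vertical Sato--Tate law holds for $y\mapsto\Kl(ay^2,\ell)$, so the mean of $|K_\ell|$ over $\F_\ell^\times$ tends to $8/3\pi<0.85$ as the prime $\ell$ grows (see \cite{Katz} and \cite[(3.4)]{FM03}). Thus the Brun--Titchmarsh inequality modulo $m_1$ gives
\[
\sum_{p\le x/m}|K_{m_1}(h/m_2p)|\ll0.85^{\omega(m_1)}\frac x{m\log x}.
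\]
We have $\delta x^{1-\alpha-2\sigma}\le m\le x^{1-\alpha}$, so $m_2>1$. Fix all the prime factors of $m$ except one prime factor of $m_2$. That prime exceeds $x^\delta$ and lies in an interval $[U,Ux^{3\sigma}]$, so the sum of its reciprocal is $\ll\sigma/\delta$. The total is therefore
\[
\ll\pi(x)\frac\sigma\delta\prod_{z<\ell\le x^{2\sigma}}\Big(1+\frac{1.7}\ell\Big)\prod_{x^{2\sigma}<\ell\le x^\delta}\Big(1+\frac{0.85}\ell\Big)\prod_{x^\delta<\ell\le x}\Big(1+\frac2\ell\Big)\ll\pi(x)\,\delta^{38-1.7-32.3-2},
\]
where $\ell$ runs over primes. The last exponent equals $2$.
\end{proof}

\subsection{Sums of products of Kloosterman sums}

Let $p\nmid2a$, let $\F$ be a finite extension of $\F_p$, and let $\psi(y)=\e(\tr_{\F/\F_p}(y)/p)$. Put $K_\F(y)=|\F|^{-1/2}\sum_{\nu\in\F^\times}\psi(\nu+ay^2/\nu)$ for $y\in\F^\times$, and $K_\F(0)=K_\F(\infty)=0$.

\begin{lemma}\label{lem:complete}
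Let $g_1,\dots,g_r\in\F(X)$ be non-constant, of degree at most $2$, with simple poles. Suppose that $g_i=\pm g_1$ for an odd number of indices $i$, and that for every other $i$ the functions $g_1+g_i$ and $g_1-g_i$ have a common pole in $\mathbb P^1$. Then, for all $s\in\F$,
\[
\sum_{y\in\F}\psi(sy)\prod_{i\le r}K_\F(g_i(y))\ll r2^r|\F|^{1/2},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We use the following properties of the normalized Kloosterman sheaf \cite[4.1.1, 10.4.5, 11.1]{Katz}. It is lisse on $\mathbb G_m$, of rank $2$, pure of weight $0$ and tame at $0$. Its geometric monodromy group is $\SL_2$. On its pull-back by $y\mapsto y^2$, wild inertia at $\infty$ acts through the Artin--Schreier characters attached to $\pm2y$.

Let $\cF_i$ be its pull-back by $ag_i^2$. All the $\cF_i$ are lisse on an open set $U\subset\mathbb A^1$ omitting at most $4r$ points, and each has geometric monodromy group $\SL_2$. At any point of $\mathbb P^1$, wild inertia acts on $\mathrm{Ad}(\cF_i)$ through the characters attached to $0$ and $\pm4\sqrt a\,g_i$. If $g_i\ne\pm g_1$, looking at a common pole of $g_1\pm g_i$ shows that $\mathrm{Ad}(\cF_i)\not\simeq\mathrm{Ad}(\cF_1)$. So $\cF_i$ is not geometrically a rank one twist of $\cF_1$.

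Choose representatives of the $\cF_i$ up to such twists. By the Goursat--Kolchin--Ribet criterion \cite[1.8.2]{ESDE}, their direct sum has as monodromy group the full product of the groups $\SL_2$. The factor attached to $\cF_1$ acts on $\bigotimes_i\cF_i$ through an odd tensor power. Hence no rank one twist of $\bigotimes_i\cF_i$ has coinvariants, and the group $H^2_c$ attached to our sum vanishes. The sheaf in question has rank $2^r$ and all its slopes are at most $1$. So $\dim H^1_c\ll r2^r$ by the Euler--Poincar\'e formula, and Deligne's theorem~\cite{Deligne} gives the bound.
\end{proof}

We also need a stratification theorem of Fouvry, Kowalski, Michel and Sawin \cite[\S2]{FKMS}, which builds on an idea of Xu~\cite{Xu}. Complexity is meant in the sense of~\cite{QST}.

\begin{lemma}[\cite{FKMS}]\label{lem:xu}
Let $\Sigma(\mathbf t;\F)$ be the trace function of an $\ell$-adic complex on $\mathbb A^n_{\F_p}$, mixed of integer weights. Suppose that $\sum_{\mathbf t\in\F^n}|\Sigma(\mathbf t;\F)|^{2m}\ll|\F|^{E}$ for all finite extensions $\F$ of $\F_p$. Then $\Sigma(\mathbf t;\F_p)\ll p$ outside a closed subvariety of dimension at most $E-3m$. The implied constant and the total degree of this subvariety are bounded in terms of $n$ and the complexity.
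\end{lemma}

For the rest of Section~3 we fix $\eta>0$, and implied constants may depend on $\eta$. A \emph{multiplier of length $T$} is a random integer $t$ of one of two kinds:
\begin{itemize}
\item the \emph{trivial} multiplier $t=1$, with $T=1$;
\item a \emph{long} multiplier $t=t_1t_2$, where $t_1,t_2$ are independent and uniform among the integers of $[1,T]$ and $[1,T']$ respectively, and $x^\eta\le T,T'\le x$.
\end{itemize}
A modulus $q\le x$ is \emph{admissible} if it is a prime or a product of two distinct primes, and $P^-(q)\ge x^\eta$. For a pair $e=(L,M)$ of vectors of $\Z^2$, and for $v\in\Z^2$, put
\begin{equation}\label{eq:X}
X(e)=\frac14K_q\Big(\frac{t\det(L,M)}{(v\cdot L)(v\cdot M)}\Big)\in[-1,1].
\end{equation}

\begin{lemma}\label{lem:short}
Let $q$ be admissible and let $t$ be a multiplier of length $T$. Let $v$ be independent of $t$ and uniform in $\{1,\dots,R\}^2$, where $x^\eta\le R\le x$ and $R^2T\ge x^\eta q$. Let $k\le\log x$, with $k\ll1$ if $t$ is long. Consider a list of $2k$ pairs $e=(L,M)$, with repetitions, such that
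\begin{enumerate}
\item each $\det(L,M)$ is coprime to $q$;
\item for each $p\mid q$, distinct pairs define distinct subsets $\{L,M\}$ of $\mathbb P^1(\F_p)$;
\item at least two distinct pairs $e_1,e_2$ occur an odd number of times.
\end{enumerate}
Then $\E\prod_eX(e)\ll x^{-\varpi}$, where the product is over the list.
\end{lemma}

\begin{proof}
We may assume that $(v_1,q)=1$, at a cost of $O(x^{-\eta})$. For $p\mid q$ define
\[
g_e(\rho)=\frac{\det(L,M)}{(q/p)(L_1+L_2\rho)(M_1+M_2\rho)}\in\F_p(\rho).
\]
These functions are non-constant and have simple poles, and distinct pairs give distinct sets of poles. With $\rho=v_2/v_1$ we have $4X(e)=\prod_{p\mid q}K_p(tg_e(\rho)/v_1^2)$.

Suppose first that $t=1$, and fix $v_1$. By Lemma~\ref{lem:complete} and the Chinese remainder theorem, the sum of $\prod_eX(e)$ over $v_2\mod q$, twisted by any additive character, is $\ll k^2\sqrt q$. Completing the sum over $v_2$ gives the bound $k^2\sqrt q\,(q^{-1}+R^{-1}\log q)\ll x^{-\eta/3}$.

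Now let $t$ be long. We apply H\"older's inequality in the manner of Karatsuba, as is done for trilinear sums in~\cite{FKMS}. Let $\nu(\rho,y)$ be the probability that $v_2/v_1\equiv\rho$ and $t_1/v_1^2\equiv y\mod q$. The congruence $v_1v_2'\equiv v_1'v_2\mod q$ has at most $x^{o(1)}R^2(1+R^2/q)$ solutions. Therefore
\[
q\sum_{\rho,y}\nu(\rho,y)^2\ll x^{o(1)}q\,(R^{-2}+q^{-1})(T^{-1}+q^{-1})\ll x^{-\eta/2}.
\]
Put $F(\rho,y)=\E_{t_2}\prod_{p\mid q}\prod_eK_p(t_2yg_e(\rho))$ and $m=\lceil1/\eta\rceil$. Our expectation is at most
\[
\sum\nu|F|\le\Big(\sum\nu F^{2m}\Big)^{1/2m}\le\Big(\sum\nu^2\sum F^{4m}\Big)^{1/4m},
\]
so it suffices to prove that $\sum_{\rho,y}F^{4m}\ll q$. This sum is the mean over $\mathbf t\in[1,T']^{4m}$ of $\prod_{p\mid q}\Sigma(\mathbf t;\F_p)$, where
\[
\Sigma(\mathbf t;\F)=\sum_{\rho,y\in\F}\ \prod_{i\le4m}\prod_eK_\F(\mathbf t_i\,yg_e(\rho)).
\]

We claim that $\sum_{\mathbf t\in\F^{4m}}\Sigma(\mathbf t;\F)^{2m}\ll|\F|^{6m}$. The left-hand side equals
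\[
\sum_{(\rho_j,y_j)_{j\le2m}}\Big(\sum_{s\in\F}\ \prod_{j\le2m}\prod_eK_\F(sy_jg_e(\rho_j))\Big)^{4m},
\]
and we may assume that no $y_j$ is zero and no $\rho_j$ is a pole. Call $j$ special if $g_e(\rho_j)=\pm g_{e'}(\rho_j)$ for some distinct $e,e'$. This leaves $O(1)$ values of $\rho_j$. By Lemma~\ref{lem:complete}, the inner sum is $\ll|\F|^{1/2}$ unless the following holds: for each non-special $j$ and each $i\in\{1,2\}$, there are a \emph{partner} $j'\ne j$ and a pair $e$ with
\[
y_jg_{e_i}(\rho_j)=\pm y_{j'}g_e(\rho_{j'}).
\]
To count such tuples, fix the set of special indices and all the partners, pairs and signs. Choose the $(\rho_j,y_j)$ one at a time. A special index allows $O(|\F|)$ choices. A non-special index allows $O(|\F|^{2-i})$ choices if $i$ of its two partners have already been chosen, because $g_{e_1}/g_{e_2}$ is not constant. Going through the indices in increasing and in decreasing order gives two upper bounds whose product is $O(|\F|^{4m})$. So there are $O(|\F|^{2m})$ such tuples, and the moment is $\ll|\F|^{4m}|\F|^{2m}+|\F|^{2m}|\F|^{4m}$, as claimed.

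On opening the Kloosterman sums, $\Sigma$ becomes a normalized additive character sum in $O(1)$ variables, with a rational phase of degree $O(1)$. By \cite{Deligne,QST} it is the trace function of a complex of integer weights and complexity $O(1)$. Lemma~\ref{lem:xu} gives $\Sigma(\mathbf t;\F_p)\ll p$ outside a subvariety of $\mathbb A^{4m}$ of degree $O(1)$ and codimension at least $m$. By the Schwartz--Zippel bound, $\mathbf t$ reduces into this subvariety with probability $\ll\min(T',p)^{-m}\le1/x$. Since always $\Sigma(\mathbf t;\F_p)\ll p^2$, we get $\sum F^{4m}\ll q+q^2/x\ll q$.
\end{proof}

\subsection{Randomly signed graphs}

The next lemma combines the trace method, as in~\cite{FK}, with the familiar fact that multiplying independent copies of a random sign reduces its bias. No independence between $X$ and $f$ is assumed.

\begin{lemma}\label{lem:graph}
Let $N\le x^3$, $(\log x)^3\le d\le x$ and $k=\lceil10\log x/\log d\rceil$. Consider a simple graph with at most $N$ vertices, whose edges carry fixed complex weights $w(e)$ with $\sum_e\max(1,|w(e)|^2)\le Nd$. Let $X(e)\in[-1,1]$ and $|f(L)|\le1$ be random variables on a finite probability space, indexed by the edges and the vertices respectively. Suppose that $|\E\prod X(e)|\le x^{-\eta}$ along every closed walk of length $2k$ that uses some edge an odd number of times. Then
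\[
\E\sum_{e=\{L,M\}}w(e)X(e)f(L)f(M)\ll Nd^{1-\varpi}.
\]
\end{lemma}

\begin{proof}
Split each vertex into copies of degree at most $d$, sharing out its edges and keeping the value of $f$. This leaves at most $5N$ vertices. A closed walk in the new graph gives one in the old graph with the same edges, so the hypothesis still holds.

Put $Y(e)=\E X(e)f(L)f(M)$ and $j=\lceil3/\eta\rceil$. Take $2j$ independent copies $(X_i,f_i)$ of $(X,f)$. Let $\mathbf X$ be the symmetric matrix with entries $\prod_iX_i(e)$ on the edges and $0$ elsewhere, and let $F=f_1\cdots f_j\overline{f_{j+1}\cdots f_{2j}}$. Then
\[
\sum_e|Y(e)|^{2j}=\E\sum_{e=\{L,M\}}\mathbf X(e)F(L)F(M)\le5N\,\E\|\mathbf X\|\le5N(\E\tr\mathbf X^{2k})^{1/2k}.
\]
The expected trace is the sum of $(\E\prod X(e))^{2j}$ over the closed walks of length $2k$. Those using some edge an odd number of times contribute at most $5Nd^{2k}x^{-6}$. In any other walk, at most $k$ steps lead to a new vertex, and each remaining step has at most $k+1$ possible ends. Since $4(k+1)\le\sqrt d$, the number of these walks is at most
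\[
5N4^kd^k(k+1)^k\le5Nd^{3k/2}\le5Nd^{2k}x^{-5}.
\]
Thus $\E\tr\mathbf X^{2k}\le d^{2k}/x$. As $k\le11\log x/\log d$, we obtain $\sum_e|Y(e)|^{2j}\le5Nd^{1-1/22}$. H\"older's inequality now gives
\[
\sum_e|w(e)Y(e)|\le(Nd)^{1-1/2j}\Big(\sum_e|Y(e)|^{2j}\Big)^{1/2j}\ll Nd^{1-1/(44j)}.\qedhere
\]
\end{proof}

\subsection{A bilinear estimate in the modulus}

Let $\cQ$ be a family of at most $Q\le x$ admissible moduli, where repetitions are allowed and are treated as different members. Let $1\le B\le C\le x^{1/2}$ and $\Lambda\ge C/B$. For each $q\in\cQ$, let $\beta_q(b)$ and $\gamma_q(c)$ be bounded by $1$ and supported on integers $b\sim B$ and $c\sim C$ that are coprime to $q$ and have no prime factor below $x^\eta$. For $1\le\ell\le\Lambda$ and $\rho\in(\Z/\ell\Z)^\times$, let $|w_q(\ell,\rho)|\le r_q(\ell,\rho)$, where the $r_q(\ell,\rho)$ are non-negative integers with
\begin{equation}\label{eq:W}
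\sum_{\ell\le\Lambda}\max_\rho\sum_{q\in\cQ}r_q(\ell,\rho)^2\le QW.
\end{equation}

\begin{proposition}\label{prop:bilinear}
Let $t$ be a multiplier of length $T$, and put $V=(BC/\Lambda)^{1/2}$ and $d=WB/C$. Suppose that for all $q\in\cQ$,
\begin{equation}\label{eq:hyp}
V\ge x^{2\eta},\qquad V^2T\ge x^{3\eta}q,\qquad P^-(q)\ge x^{2\eta}\Lambda C/B.
\end{equation}
Suppose also that $(\log x)^3\le d\le x$, and that $d\ge x^\eta$ if $t$ is long. Then
\[
\E\sum_{q\in\cQ}\sum_{\ell\le\Lambda}\ \ssum{b,c\\(b,c)=(\ell,bc)=1}w_q(\ell,c\bar b)\beta_q(b)\gamma_q(c)K_{qbc}(t\ell)\ll QWBC\,d^{-\varpi}.
\]
\end{proposition}

\begin{proof}
The triples $(b,c,\ell)$ with $(b,c)=(\ell,bc)=1$ correspond bijectively to the pairs of primitive column vectors $(u,b)$, $(u',c)$ with $(b,c)=1$ and $uc-u'b=\ell$, taken modulo the translations $(u,u')\mapsto(u+nb,u'+nc)$. By \eqref{eq:twist},
\begin{equation}\label{eq:split}
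K_{qbc}(t\ell)=K_q(t\ell/bc)\,K_b(tu/q)\,K_c(tu'/q).
\end{equation}

We first change coordinates. For each primitive $v=(v_1,v_2)$ fix $\Gamma_v\in\SL_2(\Z)$ with bottom row $v$. For each reduced fraction $u/b$ modulo $1$, use Dirichlet's theorem to choose coprime $s,v_1$ with $1\le v_1\le V$ and $|sb-v_1u|\le b/V$. Define $v_2\in[1,v_1]$ by $sv_2\equiv1\mod{v_1}$. After a translation, $s$ is the top left entry of $\Gamma_v$. Write
\[
(u,b)=\Gamma_vL,\qquad(u',c)=\Gamma_vM,
\]
and call $(v,L)$ the \emph{chosen representation} of $u/b$. The vectors $L,M$ are primitive, and
\[
b=v\cdot L,\quad c=v\cdot M,\quad\det(L,M)=\ell,\quad L_2=sb-v_1u,\quad bM_2-cL_2=v_1\ell.
\]
Let $R<2V$ be the power of $2$ with $R/2<v_1\le R$. Since $V^2\Lambda=BC$, these relations give
\begin{equation}\label{eq:box}
\|L\|\asymp B/R,\qquad L_2\ll B/V,\qquad\|M\|\ll C/R,\qquad M_2\ll C/V,
\end{equation}
with absolute constants.

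Next, for fixed $R$, we define a bipartite graph which does not depend on $v$ or $t$. It is a disjoint union over $q\in\cQ$. For each $q$, the left and right vertices are the primitive vectors $L$ and $M$ satisfying \eqref{eq:box}. If $\ell=\det(L,M)\in[1,\Lambda]$, there is a unique unit $\rho$ with $M\equiv\rho L\mod\ell$. We join $L$ to $M$ when $r_q(\ell,\rho)\ge1$, and give this edge the weight $w(e)=w_q(\ell,\rho)$. The point is that $v\cdot M\equiv\rho\,v\cdot L\mod\ell$ for every $v$.

Since $V\le B$, there are $O(B^2/RV)$ vectors $L$ and $O(C^2/RV)$ vectors $M$. Given $L$ and $\ell$, the possible $M$ form a progression with step $L$, so there are $O(C/B)$ of them. By \eqref{eq:W}, there is $N\asymp QC^2/RV$ such that the graph has at most $N$ vertices and $\sum_e\max(1,|w(e)|^2)\le Nd$. Note that
\begin{equation}\label{eq:size}
R^2Nd\asymp QWBC\cdot R/V.
\end{equation}

Let $v$ be uniform in $\{1,\dots,R\}^2$. If $v$ is not primitive or $v_1\le R/2$, put $f=0$. Otherwise put $f(M)=\gamma_q(c)K_c(tu'/q)$ on right vertices. On left vertices put $f(L)=\beta_q(b)K_b(tu/q)$ if $(v,L)$ is a chosen representation, and $f(L)=0$ if not. We have $f\ll1$, because $b$ and $c$ have $O(1)$ prime factors. By \eqref{eq:split}, the part of our sum attached to $R$ is
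\begin{equation}\label{eq:partR}
4R^2\,\E\sum_{e=(L,M)}w(e)X(e)f(L)f(M)\1_{(v\cdot L,\,v\cdot M)=1},
\end{equation}
with $X(e)$ as in \eqref{eq:X}. By \eqref{eq:size}, the values $R<Vx^{-\eta}$ contribute $O(QWBCx^{-\eta})$ in total. So assume that $R\ge Vx^{-\eta}$. Then $R\ge x^\eta$ and $R^2T\ge x^\eta q$.

If $f(L)\neq0$, a common prime factor of $v\cdot L$ and $v\cdot M$ is at least $x^\eta$ and divides $\ell$. For a given edge this happens with probability $O(x^{-\eta})$. We may therefore drop the coprimality condition from \eqref{eq:partR}, with an error $O(R^2Ndx^{-\eta})$.

The determinant of any two vertices is $\ll C^2/RV\le x^\eta\Lambda C/B$, so by \eqref{eq:hyp} it is less than $P^-(q)$ in absolute value. Thus two vertices which are proportional modulo some $p\mid q$ are equal up to sign. For given $q$, at most four edges share the same set $\{\pm L,\pm M\}$. Split the edges into four classes so that this set determines the edge within each class. A closed walk in one class then satisfies conditions (1) and (2) of Lemma~\ref{lem:short}. The edges that it uses an odd number of times form a graph with even degrees, so if there is one such edge there are at least two, which is condition (3).

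Hence Lemma~\ref{lem:short} provides the hypothesis of Lemma~\ref{lem:graph}, with a smaller $\eta$. It follows that \eqref{eq:partR} is $\ll R^2Nd^{1-\varpi}$. We sum over $R$ using \eqref{eq:size}.
\end{proof}

\section{Argument for the upper bound}

We prove the two theorems together. Let $0\le\lambda\le1/2$, with $\lambda=0$ for Theorem~\ref{thm:few}, and let $1\le h\le x^{1/2}$. We keep the parameters $\delta,\kappa,\sigma,z$ of Section~\ref{sec:sieve}. The constant in $O(\delta\pi(x))$ is always absolute. Other implied constants may depend on $\delta$.

\subsection{Initial setup}

Choose a smooth $\phi$ with $\1_{[2\delta,1-\delta]}\le\phi\le\1_{[\delta,1]}$. Put $D=x^{1/2-2\sigma}$ and
\[
\mu_D(n)=\ssum{d\mid n,\ d\le D\\d\text{ rough}}\mu(d).
\]
The function $\theta(n)\mu_D(n)$ is a sum over divisors $d\le x^{1/2-\sigma}$ of $n$, with coefficients bounded by $1$. So Proposition~\ref{prop:level} and Lemma~\ref{lem:sieve} give
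\[
\sum_{n\text{ rough}}\phi(n/x)\mu_D(n)\Kl(ah^2,n)=O(\delta\pi(x)).
\]
The rough $n$ which are not squarefree, or not coprime to $h$, contribute $O(x/z)$. Since $\mu_D(p)=1$ for $p>D$, we obtain
\begin{equation}\label{eq:start}
S(h)=-\ssum{n\text{ rough, squarefree}\\\omega(n)\ge2}\phi(n/x)\mu_D(n)K_n(h)+O(\delta\pi(x)).
\end{equation}

Write $n=p_1\cdots p_J$ with $p_1<\dots<p_J$, so that $2\le J\le1/\kappa$. Split the sum into boxes $p_i\sim x^{u_i}$, where the $x^{u_i}$ are powers of $2$. For the boxes that contribute, $\sum u_i=1+O(1/\log x)$. Given $\xi>0$, call a box \emph{degenerate} if
\[
\Big|\sum_i\epsilon_iu_i-\alpha\Big|\le\xi\quad\text{for some}\quad\alpha\in\Big\{0,\ \lambda,\ \frac14,\ \frac{1+\lambda}4,\ \frac12-2\sigma,\ \frac12\Big\}
\]
and some $\epsilon_1,\dots,\epsilon_J\in\{-1,0,1\}$ which are not all equal. For each $J$ there are $O(\xi(\log x)^{J-1})$ degenerate boxes, and each contributes $O(x(\log x)^{-J})$. We fix $\xi<\kappa$, depending only on $\delta$, so small that their total contribution is at most $\delta\pi(x)$. We then put $\eta=\xi^3$.

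In a non-degenerate box the primes $p_i$ run independently over disjoint intervals, and $\mu_D(n)$ is constant. We sort these boxes into four classes, placing each in the first class that applies:
\begin{itemize}
\item[(B)] $u_J>1/2$, or else $J\ge4$ and $u_{J-2}>1/4$;
\item[(U)] $J\ge3$ and $u_{J-2}<(1+\lambda)/4$;
\item[(E)] $J=3$ and $\min(u_2-u_1,u_3-u_2)<\lambda$;
\item[(C)] the remaining boxes, for which $J=3$.
\end{itemize}
Let $S_B,S_U,S_E,S_C$ be the corresponding parts of the sum in \eqref{eq:start}. Then
\begin{equation}\label{eq:decomp}
|S(h)|\le|S_B(h)|+|S_U(h)|+|S_E(h)|+|S_C(h)|+O(\delta\pi(x)).
\end{equation}
When needed, we write $\phi(n/x)$ as an absolutely convergent integral of $(n/x)^{iy}$, which separates the variables $p_i$.

\subsection{Bounding the boundary sum $S_B$}

\begin{lemma}\label{lem:B}
We have $S_B(h)=O(\delta\pi(x))$.
\end{lemma}

\begin{proof}
Suppose that $n=pm\le x$ with $p>x^{1/2}$ and $m>1$. Then $\mu_D(n)=-\sum_{d\mid m,\,d>D}\mu(d)$. Each term has $m/d<x^{2\sigma}$, so $|\mu_D(n)|\le\tau^*(n)$. The sum is empty unless $p<x^{1/2+2\sigma}$.

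In the other case $n=pp'p''m\le x$ with three primes above $x^{1/4}$, and $1<m<x^{1/4}$. A divisor of $n$ below $D$ contains at most one of the three primes. Since $\sum_{d\mid m}\mu(d)=0$, we see that $\mu_D(n)$ is the sum of $\sum_{d\mid m,\,pd>D}\mu(d)$ and of the two analogous expressions with $p'$ and $p''$. As $pm<x^{1/2}$, each term again has $m/d<x^{2\sigma}$, so $|\mu_D(n)|\le3\tau^*(n)$. If the first sum is non-empty then $p'p''<x/D$, so $p'<x^{1/4+2\sigma}$, and similarly for the other two.

In both cases Lemma~\ref{lem:hooley} applies.
\end{proof}

\subsection{Bounding the unbalanced sum $S_U$}

\begin{lemma}\label{lem:U}
Let $t$ be a multiplier of length $T\ge x^{\lambda-\xi}$. Let $\cL\subset[1,x^{\xi/3}]$ be a non-empty set of integers, with $|\cL|\ge x^\eta$ if $t$ is long. Then
\[
\E\sum_{l\in\cL}|S_U(tl)|\ll x|\cL|^{1-\varpi}(\log x)^{O(1)}.
\]
\end{lemma}

\begin{proof}
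Consider one box of class (U). Put $u_J$ and $u_{J-1}$ into two different bins. Go through the other $u_i$, adding each to a bin if the total of that bin stays below $1/2$. Let the final totals be $1/2-y_1$ and $1/2-y_2$. By non-degeneracy $y_1,y_2>\xi$, and each unplaced $u_i$ exceeds $\max(y_1,y_2)+\xi$. The unplaced $u_i$ add up to $y_1+y_2+o(1)$, so there is exactly one of them. It is at most $u_{J-2}$.

We group the primes accordingly and split the two products dyadically. It is then enough to show that $\E\sum_{l\in\cL}|\cT(tl)|^2\ll x^2|\cL|^{1-\varpi}(\log x)^4$ for
\[
\cT(h)=\sum_{p\sim P}\sum_{b\sim B}\sum_{c\sim C}\alpha_p\beta_b\gamma_cK_{pbc}(h).
\]
Here the coefficients are bounded by $1$, the number $pbc$ is rough and squarefree on their support, and
\begin{equation}\label{eq:PBC}
PBC\asymp x,\qquad P\le x^{(1+\lambda)/4-\xi},\qquad x^\xi B\ll C\ll x^{1/2-\xi}.
\end{equation}

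We have $K_{pbc}(h)=K_c(h/pb)K_{pb}(h/c)$. The first factor is bounded and depends on $pb$ only modulo $c$. Let $F\ge\1_{[1,2]}$ be smooth and supported in $[1/2,3]$. Cauchy's inequality over $c$ and the class of $pb$ gives
\[
|\cT(h)|^2\ll C^2\sum_cF\Big(\frac cC\Big)\sum_{pb\equiv p'b'\mod c}\alpha_p\beta_b\overline{\alpha_{p'}\beta_{b'}}\,K_{pb}(h/c)K_{p'b'}(h/c).
\]
The terms with $pb=p'b'$ contribute $\ll C^2x\ll x^{2-2\xi}$. The other terms with $(pb,p'b')>1$ contribute $\ll x^{2+o(1)}/z$, by the divisor bound. Both are acceptable.

In the remaining terms write $pb-p'b'=cm$. By symmetry it suffices to treat $1\le m\le8PB/C$. We have $1/c\equiv-m/p'b'\mod{pb}$ and $1/c\equiv m/pb\mod{p'b'}$, so by \eqref{eq:twist},
\[
K_{pb}(h/c)K_{p'b'}(h/c)=K_{pp'bb'}(hm).
\]
To remove $c$, write
\[
F\Big(\frac{pb-p'b'}{mC}\Big)=\int mC\,\widehat F(mC\zeta)\,\e(\zeta pb)\,\e(-\zeta p'b')\,\dd\zeta.
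\]
For $m$ in a dyadic range $m\sim M$, we have $mC\widehat F(mC\zeta)\ll MC(1+MC|\zeta|)^{-2}$, and this majorant has bounded integral. There are $O(\log x)$ such ranges. So it suffices to prove, for all real $\zeta$ and all $|\epsilon_m|\le1$, that
\begin{equation}\label{eq:goal}
\E\sum_{p\ne p'}\ \ssum{l\in\cL\\m\le8PB/C}\epsilon_m\ssum{(b,b')=1\\pb\equiv p'b'\mod m}\alpha_p\beta_b\e(\zeta pb)\,\overline{\alpha_{p'}\beta_{b'}\e(\zeta p'b')}\,K_{pp'bb'}(tlm)\ll P^2B^2|\cL|^{1-\varpi}(\log x)^3.
\end{equation}

We apply Proposition~\ref{prop:bilinear} with both variables of size $B$. The moduli $q=pp'$ are indexed by ordered pairs, and we take $Q=P^2$, $\Lambda=8x^{\xi/3}PB/C$ and
\[
w_q(\ell,\rho)=\ssum{lm=\ell,\ l\in\cL,\ m\le8PB/C\\p\equiv\rho p'\mod m}\epsilon_m.
\]
Let $r_q(\ell,\rho)$ be the number of terms in this sum. By \eqref{eq:PBC},
\[
1\le\Lambda\ll Px^{-2\xi/3},\qquad V^2=B^2/\Lambda\asymp x^{1-\xi/3}P^{-2}\ge x^{1/4},\qquad V^2T\gg x^{2\xi}P^2,
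\]
so \eqref{eq:hyp} holds. If $\ell=l_1m_1=l_2m_2$ then $[m_1,m_2]\le\ell\le P$, so for every $\rho$ there are $O(P^2/[m_1,m_2])$ pairs with $p\equiv\rho p'\mod{[m_1,m_2]}$. As $l_1,m_1,m_2$ determine $l_2$, the left-hand side of \eqref{eq:W} is
\[
\ll P^2|\cL|\sum_{m_1,m_2\le x}\frac1{[m_1,m_2]}\ll P^2|\cL|(\log x)^3.
\]
We may therefore take $d=W$ to be a large constant times $|\cL|(\log x)^3$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{Bounding the sum $S_E$ over nearly equal primes}

\begin{lemma}\label{lem:E}
With $H=x^\lambda$, we have $\sum_{h\le H}|S_E(h)|\ll Hx^{1-\varpi}$.
\end{lemma}

\begin{proof}
In a box of class (E) we have $\lambda<4u_1-1-4\xi$ and $\Delta:=\min(u_2-u_1,u_3-u_2)<\lambda-\xi$. Let $b\sim B$ and $c\sim C$ be two of the primes with $C/B=x^\Delta$, and let $q\sim P$ be the third. Apply Proposition~\ref{prop:bilinear} with $t=1$, $Q=P$, $\Lambda=W=H$ and $r_q=1$. The weight $w_q(h,\rho)$ is the complex number of modulus one, depending only on $h$, that removes the absolute value.

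It remains to check the hypotheses. We have $d=HB/C\ge x^\xi$. From $u_3\le1-2u_1+o(1)$ we get $HP^2\le x^{1-3\xi}$, so $V^2\asymp x/PH\ge x^{3\xi}P$. Finally $\Delta\le1/3-u_1+o(1)$ and $u_1\le1/3$, so
\[
\lambda+\Delta\le3u_1-2/3-4\xi+o(1)\le u_1-3\xi.
\]
This gives $P\ge x^{3\xi}HC/B$, and \eqref{eq:hyp} holds.
\end{proof}

\subsection{Bounding the central sum $S_C$}

\begin{lemma}\label{lem:C}
We have $|S_C(h)|\le\big(0.296\max(0,1-15\lambda)^2+o(1)\big)\pi(x)$, uniformly in $h$ and $\lambda$.
\end{lemma}

\begin{proof}
We use an estimate of Fouvry and Michel \cite[Proposition~7.2]{FM07}, in the form stated in \cite[Lemma~4.8]{MX}. Let $q\nmid ah$ be prime. Let $\alpha_m,\beta_n,\gamma_{m,n}$ be bounded, with $\gamma_{m,n}$ depending on $m$ only modulo $n$. Then
\begin{equation}\label{eq:FM}
\ssum{m\sim M,\ n\sim N\\(mn,q)=1}\alpha_m\beta_n\gamma_{m,n}\big(K_q(h/mn)^2-1\big)\ll MN\big(q^{-1/8}+q^{1/8}N^{-1/4}+(N/M)^{1/2}\big).
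\end{equation}

In a box of class (C) we have $|\mu_D(n)|\le2$ and $K_n(h)=k_1k_2k_3$, where $k_i=K_{p_i}(h/(n/p_i))$. Apply \eqref{eq:FM} with $(q,n,m)=(p_1,p_2,p_3)$ and $\gamma=k_2^2$. Then apply it with $(p_2,p_1,p_3)$ and with $(p_3,p_1,p_2)$, taking $\gamma=1$. Each time $q\le x^{1/2}$, $N\ge x^{1/4+\xi}$ and $M/N\ge x^\xi$, and the $O(1)$ primes $q$ dividing $h$ are negligible. It follows that the sums of $\phi(n/x)k_1^2k_2^2$ and of $\phi(n/x)k_3^2$ over the box both equal $\sum\phi(n/x)+O(x^{1-\varpi})$. By Cauchy's inequality the same quantity bounds $\sum\phi(n/x)|K_n(h)|$. The prime number theorem now gives
\[
|S_C(h)|\le(2I(\lambda)+o(1))\pi(x),\qquad I(\lambda)=\iint_{\cU(\lambda)}\frac{\dd u_1\,\dd u_2}{u_1u_2u_3},
\]
with $\cU(\lambda)$ as in \eqref{eq:U}.

The triangle $\cU(0)$ has area $1/192$, and
\[
I(0)=\int_{1/4}^{1/3}\log\Big(\frac{1-2u}u\Big)\frac{\dd u}{u(1-u)}=\int_2^3\frac{\log(s-1)}s\,\dd s=0.1472\ldots
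\]
The three affine functions in \eqref{eq:U} all equal $1/15$ at the point $u^*=(4,5,6)/15$. So $\cU(\lambda)$ is empty for $\lambda\ge1/15$. For $\lambda<1/15$ it is the image of $\cU(0)$ under the homothety with centre $u^*$ and ratio $1-15\lambda$. The integrand is convex, and its value at $u^*$ is $225/8<192I(0)$. Hence $I(\lambda)\le(1-15\lambda)^2I(0)\le0.148(1-15\lambda)^2$.
\end{proof}

\subsection{Conclusion}

By \eqref{eq:decomp} and Lemmas~\ref{lem:B} and~\ref{lem:C},
\begin{equation}\label{eq:final}
|S(h)|\le|S_U(h)|+|S_E(h)|+0.296\max(0,1-15\lambda)^2\pi(x)+O(\delta\pi(x)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta<\epsilon/2$. By the upper bound sieve, all but $O(\xi H)$ integers $h\le H$ have both a prime factor $t_2\in(x^{\xi^3},x^{\xi^2}]$ and a prime factor $l\in(x^{\xi^2},x^{\xi/4}]$. The implied constant here is absolute, so by \eqref{eq:weil} the other $h$ contribute $O(\delta\pi(x))$ to the mean.

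Write the remaining integers as $h=lt_1t_2$. Let $Y$ and $T'$ be the powers of $2$ with $Y/2<l\le Y$ and $T'/2<t_2\le T'$. Then $t_1\le T:=4H/YT'$, and $T\ge x^{\lambda-\xi}\ge x^\eta$. We apply Lemma~\ref{lem:U} with $\cL=\{1,\dots,Y\}$ and the long multiplier $t_1t_2$. It shows that the sum of $|S_U(h)|$ over these $h$ is
\[
\ll\sum_{Y,T'}TT'\,xY^{1-\varpi}(\log x)^{O(1)}\ll Hx^{1-\varpi}.
\]
Insert this and Lemma~\ref{lem:E} into \eqref{eq:final}, and take $\delta$ small enough in terms of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Take $\lambda=0$, so that $S_E=0$. Fix an absolute $\delta$ for which the last term of \eqref{eq:final} is at most $0.002\pi(x)$, and put $c=\xi/3$. Let $\cL$ be the set of $h\le x^c$ with $|S(h)|>\frac3{10}\pi(x)$, and suppose that it is non-empty. Each $h\in\cL$ has $|S_U(h)|\ge0.002\pi(x)$. Lemma~\ref{lem:U} with the trivial multiplier gives
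\[
|\cL|\,\pi(x)\ll x|\cL|^{1-\varpi}(\log x)^{O(1)}.
\]
Hence $|\cL|\le(\log x)^A$ for an absolute constant $A$.
\end{proof}

\end{document}
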